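\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Finiteness of Ribbon Predecessors of Bounded Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed oriented $3$-manifold has only finitely many predecessors of bounded simplicial volume under ribbon rational homology cobordism.
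For a graph manifold, we show that the set of all predecessors is finite.
As applications, we prove the finiteness conjecture of Baldwin and Sivek for arborescent knots, and we show that for arbitrary knots it follows from a positive answer to Gordon's question on simplicial volume.
The main tool is a construction of unitary representations of bounded dimension for long Dehn fillings.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For knots $J,K\subset S^3$, write $J\le K$ if there is a concordance from $J$ to $K$ without local maxima.
Gordon \cite{Gordon} introduced this relation with the expectation that $J$ is then simpler than $K$.
He conjectured that $\le$ is a partial order, and he asked whether descending chains stabilize \cite[Question 6.2]{Gordon} and whether the simplicial volume of the exterior is monotone \cite[Question 6.4]{Gordon}.
Agol \cite{Agol2} proved the conjecture.
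Baldwin and Sivek \cite{BS} strengthened the first question to the conjecture that every knot has only finitely many predecessors.
Baldwin, Hanselman and Sivek \cite{BHS} showed that every knot has finitely many \emph{fibered} predecessors.
This settles the conjecture for fibered $K$, a case obtained independently by Agol and Ren \cite{AR}.

The corresponding relation for $3$-manifolds is due to Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}.

\begin{definition}
A rational homology cobordism $W$ from a closed $3$-manifold $Y$ to a closed $3$-manifold $Y_+$ is a \emph{ribbon cobordism} if it is built from $Y\times I$ by attaching $1$- and $2$-handles.
In this case we write $Y\le Y_+$ and call $Y$ a \emph{predecessor} of $Y_+$.
\end{definition}

This relation is also a partial order \cite{FMZ,Huber2}.
Huber \cite{Huber1} determined it on connected sums of lens spaces, and in his classification each manifold has a finite list of predecessors.
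We study this finiteness for arbitrary $3$-manifolds.
Our main result says that it can fail only if the simplicial volumes $\|Y\|$ of the predecessors are unbounded.

\begin{theorem}\label{thm1}
Let $Y_+$ be a closed $3$-manifold and let $v\ge0$.
There are only finitely many $Y$ with $Y\le Y_+$ and $\|Y\|\le v$.
\end{theorem}

A bound on the volume leaves a great deal of freedom.
It does not restrict Dehn filling slopes, gluing maps along tori, or the number and type of Seifert pieces and of prime summands of volume zero.
Theorem \ref{thm1} bounds all of these at once.
In two situations we can also supply the volume bound.

\begin{theorem}\label{thm2}
Let $Y_+$ be a closed $3$-manifold.
\begin{enumerate}
\item If $\|Y_+\|=0$, for instance if $Y_+$ is a graph manifold, then $Y_+$ has only finitely many predecessors.
\item Suppose that $Y$ is hyperbolic, that its quaternion algebra is a division algebra, and that there is a ribbon $\Z/2$-homology cobordism from $Y$ to $Y_+$.
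Then $\|Y\|\le\|Y_+\|$, and there are only finitely many such $Y$.
\end{enumerate}
\end{theorem}

Here the quaternion algebra of $Y$ is the span of a lift of the holonomy group to $SL_2(\C)$ over the field generated by its traces \cite{MR}.

\begin{remarks*}
\leavevmode
\begin{enumerate}
\item The algebra is a division algebra if the holonomy has a Galois conjugate in $SU(2)$, and also if $Y$ is an arithmetic $\Z/2$-homology sphere.
\item We do not bound the volume of the predecessors of an arbitrary manifold.
Thus we prove the Baldwin--Sivek conjecture for arborescent knots (Corollary \ref{cor2}), but for general knots we only reduce it to Gordon's volume question (Corollary \ref{cor1}).
\end{enumerate}
\end{remarks*}

\subsection*{Outline of the proof and organization}
By a theorem of Gerstenhaber and Rothaus \cite{GR}, unitary representations of $\pi_1Y$ extend over a ribbon cobordism.
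Hence, for each $N$, the $U(N)$ Chern--Simons invariants of all predecessors of $Y_+$ lie in one finite set, and their twisted Betti numbers are at most a constant times $N$.
We prove that no infinite family of bounded volume has both properties.

The main difficulty is to find representations of a sequence of Dehn fillings $M(s_i)$ whose dimension does not depend on $i$.
Finite quotients do not suffice: the $1/i!$-surgeries on a knot eventually have no nontrivial quotient of any given order.
We instead map $\pi_1M$ onto a virtually free group in which the filled cusps have infinite image (Lemma \ref{tree}).
We then show that the eigenvalues of the cusp groups can be moved independently, subject only to determinant conditions (Lemma \ref{eigen}).
A small motion of the eigenvalues kills the long slopes, and the resulting Chern--Simons invariants record them (Proposition \ref{key}).

Section \ref{apps} contains the applications to knots, and Section \ref{prelim} the lemmas just described.
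Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{proof1} and \ref{proof2}.

\subsection*{Conventions and notation}
Manifolds are compact, oriented and, unless stated otherwise, connected.
They are counted up to homeomorphism, and we use geometrization freely.
We write $\Delta$ for the distance between slopes.
The phrase ``for all sufficiently divisible $m$'' means for all positive multiples of some positive integer.

\section{Applications to ribbon concordance}\label{apps}

Let $X_J$ denote the exterior of a knot $J$.

\begin{corollary}\label{cor1}
For every knot $K$ and every $v\ge0$, there are only finitely many knots $J\le K$ with $\|X_J\|\le v$.
In particular, a positive answer to \cite[Question 6.4]{Gordon} implies the Baldwin--Sivek conjecture.
\end{corollary}

\begin{proof}
Let $Y_J$ be the splice of $X_J$ with the exterior $E$ of the figure-eight knot.
Gluing $E\times I$ to the exterior of a ribbon concordance shows that $Y_J\le Y_K$.
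If $J$ is nontrivial, the splicing torus is a JSJ torus and $\|Y_J\|=\|X_J\|+\|E\|$.
By Theorem \ref{thm1} there are finitely many $Y_J$, and each has finitely many JSJ tori.
So there are finitely many $X_J$, and hence finitely many $J$ by \cite{GL}.
\end{proof}

\begin{corollary}\label{cor2}
Every arborescent knot, and in particular every Montesinos knot, has only finitely many predecessors under ribbon concordance.
\end{corollary}

\begin{proof}
If $J\le K$, then the double branched covers satisfy $\Sigma_2(J)\le\Sigma_2(K)$ \cite{DLVW}.
If $K$ is arborescent, then $\Sigma_2(K)$ is a graph manifold, so Theorem \ref{thm2} leaves finitely many possibilities for $\Sigma_2(J)$.
By a theorem of Kojima \cite{Kojima}, only finitely many knots have a given double branched cover.
\end{proof}

\section{Preliminaries}\label{prelim}

\subsection{Ribbon cobordisms and Chern--Simons invariants}

For a unitary connection $B$ over a closed $3$-manifold, let $\cs(B)\in\R/\Z$ be the Cheeger--Simons invariant associated with $c_1^2-2c_2$ \cite{CheegerSimons}.
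We use the following standard properties.
\begin{itemize}
\item If $B$ is the boundary of a connection with curvature $F$ over a $4$-manifold, then $\cs(B)\equiv\int\tr\big((iF/2\pi)^2\big)$.
\item The invariant is additive under direct sums, and is preserved by complex conjugation and by pullback along maps of degree one.
\item If two connections agree outside a submanifold $U$ and near $\partial U$, their invariants differ by that of the connection they define on the double of $U$.
\item For a flat line bundle, $\cs$ is the self-linking number of $c_1$, up to sign.
\end{itemize}
Let $\CS_N(Y)$ be the set of invariants of the representations $\pi_1Y\to U(N)$.
It is finite, because $\cs$ is constant on each component of the representation variety.

\begin{definition}
A family $\mathcal F$ of closed $3$-manifolds is \emph{tame} if
\begin{enumerate}
\item $\|Y\|$ is bounded for $Y\in\mathcal F$;
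\item $\bigcup_{Y\in\mathcal F}\CS_N(Y)$ is finite for every $N$; and
\item there is a constant $b$ with $\dim H^1(Y;\alpha)\le b\dim\alpha$ for all $Y\in\mathcal F$ and all finite-dimensional unitary representations $\alpha$ of $\pi_1Y$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{riblemma}
The predecessors $Y$ of $Y_+$ with $\|Y\|\le v$ form a tame family.
\end{lemma}

\begin{proof}
Let $W$ be a ribbon cobordism from $Y$ to $Y_+$.
The map $\pi_1Y_+\to\pi_1W$ is onto, and every $\alpha\colon\pi_1Y\to U(N)$ extends to $\pi_1W$ \cite{GR}, \cite[Proposition 2.1]{DLVW}.
Hence $\CS_N(Y)\subset\CS_N(Y_+)$.
If $\pi_1Y_+$ has $g$ generators, then $\dim H^1(W;\alpha)\le gN$.
There are equally many $1$- and $2$-handles, so
$$\dim H^2(W,Y;\alpha)=\dim H^1(W,Y;\alpha)\le N+gN.$$
The exact sequence of the pair gives $\dim H^1(Y;\alpha)\le(2g+1)N$.
\end{proof}

\begin{lemma}\label{tame}
Let $\mathcal F$ be tame and let $d\ge1$.
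\begin{enumerate}
\item The members of $\mathcal F$ have boundedly many prime summands, and these summands form a tame family.
\item The covers of degree at most $d$ of members of $\mathcal F$ form a tame family.
\item One positive integer annihilates the torsion of $H^2(\widetilde Y;\Z)$ for all these covers $\widetilde Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $Y$ has $k$ prime summands.
Choose a nontrivial finite quotient of the group of each, and let $\alpha$ be the regular representation of the product.
The Mayer--Vietoris sequence gives $\dim H^1(Y;\alpha)\ge(k/2-1)\dim\alpha$, which bounds $k$.
The second claim follows by pulling back along the degree one maps to the summands.

(2) Conditions (1) and (3) follow from multiplicativity of the volume and from Shapiro's lemma.
If $\beta$ is a flat bundle of rank $N$ on $\widetilde Y$, then $\beta\oplus\bar\beta$ has $c_1=0$ and so is topologically trivial.
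Join it to the trivial connection and push the path forward to $Y$.
The curvature integral is unchanged, so
$$2\cs(\beta)=\cs\big(\Ind(\beta\oplus\bar\beta)\big)-\cs\big(\Ind\C^{2N}\big).$$
This leaves finitely many values for $\cs(\beta)$.

(3) By (2), the self-linking numbers in these covers have a common denominator $e$.
The linking form is nondegenerate, so by polarization $2e$ annihilates the torsion.
\end{proof}

\subsection{Virtually free quotients}

A \emph{piece} is a $3$-manifold whose interior is hyperbolic of finite volume, or which is Seifert fibered over an orientable orbifold of negative Euler characteristic.
A finite regular cover is \emph{$m$-characteristic} if every lift of every boundary torus $T$ corresponds to $m\,\pi_1T$.
A unitary representation is \emph{$m$-standard} if its restriction to every boundary torus $T$ is a multiple of the regular representation of $H_1(T;\Z/m)$.
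An example is the regular representation of the deck group of an $m$-characteristic cover.
Note that $m$-standard representations of equal dimension can be glued along any homeomorphisms of boundary tori.

Let $M$ be a piece and $\pi=\pi_1M$.
Let $K_m\lhd\pi$ be normally generated by the $m$-th powers of the peripheral elements and, if $M$ is Seifert fibered, of the regular fiber.
We need the following results.
\begin{enumerate}
\item[(F1)] In a finitely generated Kleinian group, every finite product of finitely generated subgroups is closed in the profinite topology \cite[Theorem 2.2]{MM}.
\item[(F2)] Suppose that $M$ is hyperbolic and $\partial M\ne\emptyset$.
There are finitely many closed quasi-Fuchsian surface subgroups such that $\pi$ acts cocompactly, with trivial or parabolic cell stabilizers, on the CAT(0) cube complex $X$ dual to the translates of their limit circles.
For all sufficiently divisible $m$, the cube complex $K_m\backslash X$ is CAT(0), the group $\pi/K_m$ is hyperbolic and acts properly on it, and each cusp group has image $(\Z/m)^2$ \cite{CF}, \cite[Section 2]{EG}.
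By \cite{Agol1}, a finite index subgroup of $\pi/K_m$ acts freely with special quotient.
\item[(F3)] A compact special cube complex maps by a local isometry to the Salvetti complex of the right-angled Artin group generated by its hyperplanes.
The map of universal covers is injective, and the image of the fundamental group is separable \cite{HW}.
\item[(F4)] Suppose that $M$ is Seifert fibered and $m\ge12$.
Then $\pi/K_m$ is a central extension by $\Z/m$ of the Fuchsian group obtained by capping the base orbifold with cone points of order $m$ (cf.\ \cite{Hempel}).
It is virtually torsion-free, since the extension splits over a surface subgroup of finite index.
A torsion-free normal subgroup of finite index gives an $m$-characteristic cover that is a circle bundle, whose fiber covers the regular fiber $m$ times.
\end{enumerate}
By (F2) and (F4), every finite cover of a piece is covered by an $m$-characteristic one, for all sufficiently divisible $m$.

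\begin{lemma}\label{tree}
Let $T_1,\dots,T_k$, $k\ge1$, be some of the boundary tori of a piece $M$, with groups $P_j$.
If $M$ is hyperbolic, let $\theta_j$ be any slope on $T_j$.
There are slopes $\sigma_j$ on $T_j$, different from $\theta_j$ in the hyperbolic case and equal to the fiber in the Seifert case, with the following property.
For all sufficiently divisible $m$, some quotient $V$ of $\pi$ acts on a tree $\T$ cocompactly, without inversions and with finite stabilizers, in such a way that
\begin{enumerate}
\item $P_j$ acts by translations on a line $A_j$, with kernel $\langle\sigma_j\rangle$;
\item the lines $A_j$ lie in distinct orbits, and the stabilizer $E_j\subset V$ of $A_j$ is abelian and acts on it by translations;
\item the group of every other boundary torus $T$ fixes a vertex and has image $H_1(T;\Z/m)$ in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a surface.}
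We find an essential two-sided surface $S$ that meets each $T_j$ in curves of slope $\sigma_j$ and misses the other boundary tori.
In the Seifert case, take disjoint essential vertical annuli.

In the hyperbolic case, the squared traces of one nontrivial element from each cusp are local coordinates on the character variety at the holonomy \cite{Thurston}.
Consider the curve through the holonomy on which $\tr^2\theta_1=\dots=\tr^2\theta_k$ and the other cusps stay parabolic.
At some ideal point $\tr\theta_1$ has a pole.
In the associated action on a tree, no $\theta_j$ fixes a vertex, whereas the other cusp groups do.
A dual essential surface has the required boundary \cite{CullerShalen}.
No component is a virtual fiber.
Otherwise a finite index subgroup would preserve a line in the tree, and all representations on the curve, including the holonomy, would be virtually reducible.
Hence all components are geometrically finite \cite{Canary}.

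In the universal cover of $M$, call the lifts of the components of $S$ \emph{sheets}, and the lifts of the $T_j$ \emph{planes}.
Since $S$ is essential, a sheet meets a plane in at most one line.
For each $j$ make the following choices.
Let $a$ be the plane stabilized by $P=P_j$, let $e$ be a sheet meeting $a$, and let $e'=u^ne$, where $u\in P\setminus\langle\sigma_j\rangle$ and $n$ is large.
Let $C$ and $C'$ be the stabilizers of $e$ and $e'$.

We claim that $a$ is the only plane meeting both $e$ and $e'$.
In the Seifert case $e$ meets just two planes, and their stabilizers intersect in the fiber subgroup, so this is clear.
In the hyperbolic case put the fixed point of $P$ at $\infty$.
The limit set of $C$ lies in $\{\infty\}$ together with a strip parallel to $\sigma_j$, and for large $n$ the strips for $C$ and $C'$ are far apart.
The cusp point of any plane meeting $e$ lies in the limit set of $C$, and the claim follows.

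\emph{Step 2: a finite cover.}
We find an $m$-characteristic cover $M'$, with group $\pi'$, such that
\begin{enumerate}
\item[(i)] consecutive sheets along a plane have distinct images in $M'$;
\item[(ii)] for each $j$, the image of $a$ is the only boundary torus of $M'$ that meets the images of both $e$ and $e'$.
\end{enumerate}
The planes meeting $e$ form finitely many $C$-orbits, and those meeting $e'$ form finitely many $C'$-orbits.
Among these, only $Ca$ and $C'a$ intersect.
By (F1) there is a finite index normal subgroup $\pi^\circ$ in whose cover (i) holds and disjoint orbits have disjoint images.
(In the Seifert case all stabilizers involved contain the fiber, and we apply (F1) to the group of the base.)
In the Seifert case $Ca=\{a\}$, so any $m$-characteristic $\pi'\subset\pi^\circ$ will do.

In the hyperbolic case we must also arrange that
\begin{equation}\label{exact}
c\in C,\quad c'\in C',\quad c'\in\pi'cP\qquad\Longrightarrow\qquad c\in\pi'P.
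\end{equation}
For this we use retractions of right-angled Artin groups, as in \cite{Minasyan}.
Let $X$ be as in (F2).
The convex hulls of the limit circles avoid a horoball at $\infty$, so the circles have uniformly bounded Euclidean diameter.
The point $\infty$ selects a side of each circle, and so defines a vertex $x\in X$ with stabilizer $P$.
Let $\mathcal H$ be the set of hyperplanes separating two points of $Cx$, and define $\mathcal H'$ from $C'$ in the same way.
Circles in $\mathcal H$ stay within a fixed distance of the strip for $C$, so $\mathcal H\cap\mathcal H'=\emptyset$ if $n$ is large.
As $C$ is finitely generated, $\mathcal H$ is a finite union of $C$-orbits, and likewise for $\mathcal H'$.
By (F1) we may shrink $\pi^\circ$ so that $\pi^\circ\mathcal H\cap\mathcal H'=\emptyset$.

For sufficiently divisible $m$ we have $K_m\subset\pi^\circ$.
Choose $\pi^\ast\lhd\pi$ of finite index, with $K_m\subset\pi^\ast\subset\pi^\circ$, such that $\pi^\ast/K_m$ acts freely on $K_m\backslash X$ with special quotient.
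Let $R$ be the Artin group given by (F3).
Reading labels along edge paths from $x$ defines a map $\delta$ from the vertices of $X$ to $R$, and its fibers are the $K_m$-orbits.
The group $Q=\pi/\pi^\ast$ acts on $R$ by signed permutations of the generators, and
$$\iota\colon\pi\to R\rtimes Q,\qquad \iota(g)=(\delta(gx),g\pi^\ast),$$
is a homomorphism with separable image.
Choose a fully invariant subgroup $R_0\subset R$ of finite index such that $(1,q)\in R_0\,\iota(\pi)$ only if $(1,q)\in\iota(\pi)$.
Let $\pi'=\iota^{-1}(R_0)$.
Changing the base vertex conjugates $\iota$, so one $R_0$ and one $\pi'$ serve for all $j$.
Since $K_m\subset\pi'\subset\pi^\ast$, the cover is $m$-characteristic.

Let $c,c'$ be as in \eqref{exact}.
Then $\delta(cx)\equiv\delta(c'x)$ modulo $R_0$.
These two elements are words in disjoint sets of generators.
The endomorphism of $R$ that kills the second set and fixes all other generators preserves $R_0$.
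Hence $\delta(cx)\in R_0$.
By the choice of $R_0$, we have $(1,c\pi^\ast)=\iota(g)$ for some $g$.
Then $g\in K_mP$ and $c\in\pi'g$, which proves \eqref{exact}.

\emph{Step 3: the tree.}
Let $\T$ be the universal cover of the graph dual to the preimage of $S$ in $M'$.
Let $V$ be the quotient of $\pi$ by the kernel of the map from $\pi'$ onto the fundamental group $F'$ of this graph.
Then $V$ acts on $\T$, and the finite index subgroup $F'$ acts freely.
Statement (3) is clear, and (1) follows from (i).

Suppose that $gA_{j'}=A_j$.
By (ii), $j'=j$ and $g=fp$, where $f\in F'$ and $p$ lies in the image of $P_j$.
The element $f$ preserves $A_j$ and belongs to a group acting freely, so it is a translation.
Hence $E_j$ acts by translations and has abelian image in $V/F'$.
Its commutator subgroup therefore fixes $A_j$ pointwise and lies in $F'$, so it is trivial.
\end{proof}

\subsection{Moving eigenvalues}

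Keep the notation of Lemma \ref{tree}.
Write $E_j=Z_j\times\langle u_j\rangle$, where $Z_j$ is the finite subgroup that fixes $A_j$ pointwise.
For a representation $\alpha$ of $V$ and a character $\zeta$ of $Z_j$, let $U_{j,\zeta}$ be the restriction of $\alpha(u_j)$ to the $\zeta$-eigenspace of $Z_j$.
The next lemma is a simultaneous version, for virtually free groups, of Borel's dominance theorem for word maps \cite{Borel}.
The deformations we use are bendings in the sense of \cite{JM}.

\begin{lemma}\label{eigen}
There is a smooth family of representations $V\to U(N)$ with the following properties.
\begin{enumerate}
\item Every vertex stabilizer acts by a multiple of its regular representation.
\item Each $U_{j,\zeta}$ has distinct eigenvalues and determinant $1$, and its size is at least $2$ and divisible by $|Z_j|$.
\item The family is parametrized by an open set of values for all the eigenvalues of all the $U_{j,\zeta}$, subject only to these determinant conditions.
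\end{enumerate}
\end{lemma}

\begin{proof}
By a \emph{line} we now mean a translate $A$ of some $A_j$.
Lines carry $V$-invariant orientations.
Write $E_A\supset Z_A$ for the corresponding conjugates of $E_j\supset Z_j$, and $V_e$ for the stabilizer of an edge $e$.

\emph{Step 1: a free subgroup.}
By M.~Hall's theorem, there is a free subgroup $F_1\lhd V$ of finite index such that every line projects to an embedded circle in $F_1\backslash\T$.
Let $F$ be the kernel of $F_1\to H_1(F_1;\Z/2)$, and denote images in $V/F$ by bars.
The circles in $F\backslash\T$ doubly cover those in $F_1\backslash\T$.

Let $A\ne A'$ be lines through $e$.
Their circles in $F_1\backslash\T$ are distinct.
Suppose that their circles in $F\backslash\T$ share an edge $\varepsilon$, and join the midpoint of $e$ to that of $\varepsilon$ by a shortest path in each circle.
The two paths project to the same mod $2$ chain in $F_1\backslash\T$.
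So neither projects to a full circle, and they coincide.
Thus the common edges form an arc that misses the edge opposite to $e$.
An element of $\bar E_A\cap\bar E_{A'}$ rotates the circle of $A$ and preserves this arc, so it lies in $\bar Z_A$.
We have shown:
\begin{enumerate}
\item[(a)] The circle of $A$ in $F\backslash\T$ has an edge that lies on the circle of no other line through $e$.
\item[(b)] The groups $\bar E_A\cap\bar E_{A'}$ and $\bar E_A\cap\bar V_e$ are contained in $\bar Z_A$.
\end{enumerate}

For a unitary character $\chi$ of $F$, put $\alpha_\chi=\Ind_F^V\chi$.
This is a monomial representation with basis indexed by $V/F$.
Let $w_A$ be the positive generator of $E_A\cap F$.
The restriction of $\alpha_\chi$ to $E_j$ has one summand for each circle in the orbit of $A_j$.
It is induced from the character of $\langle w_{A_j}\rangle$ given by the value of $\chi$ on that circle.
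The homology classes of the circles are nonzero and distinct up to sign.
So we can fix $\chi$ such that the values of $\chi$ and $\chi^{-1}$ on the circles are all distinct.

Let $n$ be a large multiple of all the $|Z_j|$, and set
$$\alpha_0=\bigoplus_{a=1}^n\alpha_{\chi_a}\oplus\bigoplus_{b=1}^n\alpha_{\chi'_b}.$$
Here $\chi_a$ is close to $\chi$, $\chi'_b$ is close to $\chi^{-1}$, and these characters are generic subject to $\prod\chi_a\prod\chi'_b=1$.
Then $\alpha_0$ satisfies (1), and each $E_j$ has simple spectrum.
If $w_{A_j}=z_0u_j^\ell$ with $z_0\in Z_j$, each summand contributes to $\det U_{j,\zeta}$ the value of its character on its circle, times $(-1)^{\ell-1}\zeta(z_0)^{-1}$.
Hence $\alpha_0$ satisfies (2).

\emph{Step 2: bending.}
Consider functions $z$ from the oriented edges of $\T$ to $GL_N(\C)$ such that
$$z(\bar e)=z(e)^{-1},\qquad z(ge)=\alpha_0(g)z(e)\alpha_0(g)^{-1},$$
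and $z(e)$ lies in the commutator subgroup of the centralizer of $\alpha_0(V_e)$.
They form a variety $\mathcal K$ isomorphic to a product of special linear groups, and the unitary $z$ form a Zariski dense real form.
Each $z$ is a $V$-invariant connection on $\T\times\C^N$.
Let $\alpha_z$ be the action of $V$ on its parallel sections.
It satisfies (1), and it is unitary if $z$ is.
The function $\det U_{j,\zeta}$ is regular and nowhere zero on $\mathcal K$, so it is identically $1$.

It suffices to find one $z\in\mathcal K$ at which the spectra are simple and the only linear relations among the differentials of the logarithms of the eigenvalues come from the determinants.
Indeed, this is a Zariski open condition, so it then holds at a unitary $z$, and the implicit function theorem gives the family.

A relation assigns a coefficient to each eigenline of each $E_j$.
Let $f_{A_j}$ act on each eigenline by $|Z_j|$ times its coefficient, and define $f_A\in\alpha_z(\C[E_A])$ for all lines by equivariance.
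Vary $z$ on the orbit of $e$ in a direction $\eta$.
The edges of this orbit in one period of $A_j$ correspond to the $V_e$-orbits of translates of $A_j$ through $e$, and each such orbit has $|V_e|/|Z_j|$ members.
So the first order variation of the eigenvalues gives $\tr\big(\eta\sum_{A\ni e}\pm f_A\big)=0$, where the signs compare orientations.
The sum commutes with $V_e$, and $\eta$ ranges over the derived algebra of the centralizer.
Hence the sum is central in the centralizer:
\begin{equation}\label{relation}
\sum_{A\ni e}\pm f_A\in\alpha_z(\C[V_e])\qquad\text{for every edge }e.
\end{equation}
We must find $z$ such that \eqref{relation} forces the coefficients to depend only on $(j,\zeta)$.

\emph{Step 3: a triangular point.}
Take $z=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$, where $\xi=(\xi^{ab})$ and $\xi^{ab}$ is an equivariant $1$-cochain with values in $\operatorname{Hom}(\alpha_{\chi'_b},\alpha_{\chi_a})$.
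The spectra are those of $\alpha_0$, and each $f_A$ is block triangular.
We evaluate \eqref{relation} at an endpoint $o$ of $e$.

Consider a diagonal block.
By (b), the matrix entries belonging to an element of $\bar E_A\setminus\bar Z_A$ occur in no term of \eqref{relation} other than $f_A$, so they vanish.
Thus each diagonal block of $f_A$ comes from $\C[Z_A\times\langle w_A\rangle]$.
Equivalently, within a block the coefficients depend only on $j$, the circle and $\zeta$.
Let $\mathcal C$ be the space of such coefficient functions.
Its dimension $D$ does not depend on $n$.
Our unknowns are now $c^a,c'^b\in\mathcal C$, and the $(a,b)$ block of \eqref{relation} is a linear system in $(c^a,c'^b)$ that depends linearly on $\xi^{ab}$ and continuously on $\chi_a,\chi'_b$.
The determinant relations always solve these systems.
By semicontinuity of rank, it is enough to show that there are no other solutions when $\chi_a=\chi$ and $\chi'_b=\chi^{-1}$ for all $a,b$, and $\xi$ is generic.

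Call $(c,c')$ \emph{matched} if $c=c'$ and this function depends only on $(j,\zeta)$.
We claim that a pair which solves the $(a,b)$ system for all $\xi^{ab}$ is matched.
Put $\alpha=\alpha_\chi$ and $\alpha'=\alpha_{\chi^{-1}}$, and let $g_A,g'_A$ be the diagonal blocks of $f_A$ defined by $c,c'$.
The $E_A$-invariant complement of $\alpha$ is the graph of the unique $y_A$ with
\begin{equation}\label{graph}
\alpha(w_A)\,y_A\,\alpha'(w_A)^{-1}-y_A=\sum_{\varepsilon\in[o,\,w_Ao]}\xi^{ab}(\varepsilon).
\end{equation}
The matrix $y_A$ intertwines the actions of $Z_A$, and the system reads
$$\sum_{A\ni e}\pm(y_Ag'_A-g_Ay_A)=0.$$
The $r$-th row of $g_A$ is the $r$-th row of $\alpha(\varphi_{A,r})$ for some $\varphi_{A,r}\in\C[Z_A]$.
If $y_{A,r}$ denotes the $r$-th row of $y_A$, the $r$-th row of the system is therefore
$$\sum_{A\ni e}\pm y_{A,r}\big(g'_A-\alpha'(\varphi_{A,r})\big)=0.$$
Because $\alpha$ is induced from $F$, the $r$-th row of $\xi^{ab}$ can be prescribed freely on one edge in each $F$-orbit.
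The matrices $\alpha(w_A)$ and $\alpha'(w_A)$ are diagonal with disjoint spectra.
By (a) and \eqref{graph}, the rows $y_{A,r}$, for $A\ni e$, can thus be prescribed independently.
Hence $g'_A=\alpha'(\varphi_{A,r})$ for all $r$.
As $\alpha'$ is faithful on $\C[Z_A]$, the element $\varphi_{A,r}$ does not depend on $r$.
This proves the claim.

Now fix a tuple $(c^a,c'^b)_{a,b}$ that is not a determinant relation.
Each unmatched pair imposes a nontrivial linear condition on its own $\xi^{ab}$.
Suppose first that one function of $(j,\zeta)$ is the value of more than half of the $c^a$ and of more than half of the $c'^b$.
After subtracting it from every entry, we have $t\ge1$ nonzero entries.
Such tuples depend on $tD$ parameters and have at least $tn/2$ unmatched pairs.
All remaining tuples have at least $n^2/2$ unmatched pairs, and they depend on $2nD$ parameters.
If $n>4D$, the conditions outnumber the parameters in both cases.
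So for generic $\xi$ no such tuple is a solution.
\end{proof}

\section{The proof of Theorem \ref{thm1}}\label{proof1}

We first bound Dehn fillings and then gluing maps.
Let $T_1,\dots,T_k$ be boundary tori of a piece $M$, and let $s_i=(s_i^1,\dots,s_i^k)$ be a sequence of tuples of slopes on them.
We say that $s_i$ \emph{diverges} if for every $j$ the length of $s_i^j$ (when $M$ is hyperbolic) or its distance from the fiber (when $M$ is Seifert fibered) tends to infinity.

\begin{proposition}\label{key}
Suppose that $k\ge1$ and that $s_i$ diverges.
After passing to a subsequence, the following hold for all sufficiently divisible $m$.
\begin{enumerate}
\item For large $i$, the filling $M(s_i)$ has an $m$-standard representation whose dimension does not depend on $i$.
\item Suppose that closed manifolds $Y_i$ are glued along tori from $M(s_i)$ and from manifolds that have $m$-standard representations of bounded dimension.
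Then the family $\{Y_i\}$ is not tame.
\end{enumerate}
\end{proposition}

\begin{proof}
In the hyperbolic case, pass to a subsequence in which the direction of each $s_i^j$ converges.
Let $\theta_j$ be the limit if it is rational, and any slope otherwise.
Apply Lemmas \ref{tree} and \ref{eigen}.
In both cases $\Delta(s_i^j,\sigma_j)\to\infty$.

Suppress $i$, and write the image of $s^j$ in $E_j$ as $z_ju_j^{t_j}$ with $z_j\in Z_j$.
Then $|t_j|\to\infty$.
A representation kills $s^j$ exactly when $\lambda^{t_j}=\zeta(z_j)^{-1}$ for every $\zeta$ and every eigenvalue $\lambda$ of $U_{j,\zeta}$.
The solutions of this equation become dense in the circle.
For large $i$ we can therefore impose it on all but one eigenvalue of each $U_{j,\zeta}$, while staying as close as we like to a fixed point of the parameter set.
The last eigenvalue then satisfies it too, by Lemma \ref{eigen}(2).
The resulting representation is $m$-standard by Lemmas \ref{tree}(3) and \ref{eigen}(1).
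This proves (1).

For (2), multiply two eigenvalues of one $U_{1,\zeta}$ by $e^{2\pi\sqrt{-1}x}$ and $e^{-2\pi\sqrt{-1}x}$, and keep all other eigenvalues fixed.
This gives a path of representations $\alpha_x$ for $|x|\le1/|t|$, where $t=t_1$.
Let $U\subset Y_i$ be the solid torus attached to $T_1$.
On all other boundary tori of $M$ the path is constant up to a smooth family of conjugations.
So, for some $\mu$ independent of $i$, the path $\alpha_x^{\oplus\mu}$ extends to a path of flat connections on $Y_i\setminus U$, of rank independent of $i$.
For $x=l/t$ with $l\in\{-1,0,1\}$, it extends to a flat connection $B_l$ on $Y_i$.
We compare the $\cs(B_l)$ in the manner of Kirk and Klassen \cite{KK}.

Let $p,q\in\R/\Z$ be meridional and longitudinal coordinates on $U$, and let $t'$ be the exponent of $u_1$ in the image of the longitude.
The fraction $t'/t$ has denominator $\Delta(s^1,\sigma_1)$.
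Put $\omega=t\psi\,dp+t'\,dq$, where $\psi$ is a radial function equal to $0$ near the core and to $1$ near $\partial U$.
Over $U$, the connection $B_0$ is a sum of flat line bundles.
Extend the path over $U$ by adding $\pm2\pi\sqrt{-1}\,x\omega$ on the $2\mu$ moving summands.
Call its value at $x=l/t$ the connection $B'_l$.
The curvature integral of the path vanishes outside $U$, because the path is flat there.
Since $(d(x\omega))^2=2x\,dx\wedge\omega\wedge d\omega$ and $\int_U\omega\wedge d\omega=\pm tt'$, we get
$$\cs(B'_l)-\cs(B_0)=\pm2\mu l^2t'/t.$$

The connections $B_l$ and $B'_l$ agree outside $U$.
On the double $S^2\times S^1$ of $U$, the moving summands define product connections.
They have degrees $l$ and $-l$ on $S^2$ and holonomies $h_1+lt'/t$ and $h_2-lt'/t$ in $\R/\Z$ along $S^1$, where $h_1,h_2$ do not depend on $l$.
By extending over $S^2\times D^2$, one sees that the invariant of such a connection is twice its degree times its holonomy, up to a fixed sign.
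Thus
$$\cs(B_l)-\cs(B'_l)=\pm\mu\big(2l(h_1-h_2)+4l^2t'/t\big).$$
The signs do not depend on $l$, so
$$\cs(B_1)+\cs(B_{-1})-2\cs(B_0)=c\mu\,t'/t\qquad\text{with }|c|\in\{4,12\}.$$
The order of the right side in $\R/\Z$ tends to infinity with $i$.
So the $\cs(B_l)$ do not lie in a finite set.
\end{proof}

\begin{proposition}\label{gluing}
Fix finitely many pieces with nonempty boundary and a pairing of their boundary tori.
A tame family contains only finitely many manifolds obtained by gluing these pieces without matching two Seifert fibers.
\end{proposition}

\begin{proof}
We begin with a homological observation.
Let a closed, possibly disconnected $3$-manifold be cut along tori, and let $e$ annihilate the torsion of its second cohomology.
For an integral class $x$ of degree one on the cut manifold, let $x^\pm$ be its restrictions to the two sides of the tori.
We claim that
\begin{equation}\label{link}
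x^+\equiv x^-\pmod n\qquad\Longrightarrow\qquad n^2\ \text{ divides }\ e\sum_T\langle x^+\cup x^-,[T]\rangle,
\end{equation}
where each torus is oriented as the boundary of its positive side.
Write $x^+-x^-=ny$.
By Mayer--Vietoris, $ey=x_1^+-x_1^-$ for some $x_1$.
Then $x_2=ex-nx_1$ has $x_2^+=x_2^-$.
The class $x\cup x_2$ evaluates to zero on the boundary of the cut manifold, so $\sum y\cup x_2^+=0$.
Hence $e\sum x^+\cup x^-=en\sum y\cup x^+=n^2\sum y\cup x_1^+$, as claimed.

Call a slope $\sigma$ on a boundary torus $T$ of a piece $M$ \emph{good} if some finite cover of $M$ has an integral class $x$ that vanishes on the lifts of $\sigma$ and of $\partial M\setminus T$, but not on all lifts of $T$.
The slope given by Lemma \ref{tree} with $k=1$ is good: pull back a class from a finite graph $F\backslash\T$ in which $A_1$ projects to an embedded circle.
So Seifert fibers are good, and every boundary torus of a hyperbolic piece has two good slopes.
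Fix these slopes and their classes.
By passing to further covers, we may assume that all classes for $M$ live on one $m$-characteristic cover $\widetilde M$, with the same $m$ for all pieces.
For Seifert pieces we take $\widetilde M=\Sigma\times S^1$ as in (F4).

Identify the cohomology of each lift of $T$ with $H^1(T;\Z)$ by means of $m\,\pi_1T\cong\pi_1T$.
Let $\sigma^*$ be a primitive class vanishing on $\sigma$.
The nonzero restrictions of $x$ to the boundary have the form $w_1\sigma^*,\dots,w_r\sigma^*$, and we call the $w_a$ the \emph{weights} of $x$.
Given some copies of the $\widetilde M$, with some of their boundary tori glued by lifts of the gluing maps, we can complete them to a cover of the closed manifold by adding further copies.
We give these further copies the zero class.
Below, the number of copies does not depend on the gluing maps.
So \eqref{link} holds with a fixed $e$, by Lemma \ref{tame}(3).

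Suppose now that there is an infinite sequence of distinct manifolds as in the statement.
Let $\sigma,\sigma'$ be chosen good slopes on the two sides of a torus, with classes $x,x'$ and weights $w_a,w'_b$.
Suppose that $n=\Delta(\sigma,\sigma')\neq0$.
Then $\sigma^*\equiv\kappa\sigma'^*$ modulo $n$ for some $\kappa$ prime to $n$.
Take a copy with class $w'_bx$ for each $b$, and a copy with class $\kappa w_ax'$ for each $a$.
Glue the $a$-th torus of the $b$-th copy to the $b$-th torus of the $a$-th copy.
The sum in \eqref{link} is $\pm\kappa n\sum w_a^2\sum w_b'^2$.
Hence $n$ is bounded.

Pass to a subsequence in which all these distances are constant.
We may then assume that the gluing maps between hyperbolic pieces are constant.
We may also assume that each other gluing map is a fixed map composed with Dehn twists along the fibers on its Seifert sides.
Twisting along vertical annuli moves these twists between the boundary tori of a Seifert piece.
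So it remains to bound the total twist at each Seifert piece $M$.

Let $T_1,\dots,T_r$ be the boundary tori of $M$, and let $h$ be the fiber.
On $T_j$ pick a chosen good slope $\rho_j\ne h$ of the opposite side, and normalize $\rho_j^*(h)=\Delta_j>0$.
Put $f=\prod\Delta_j$, and assign the class $(f/\Delta_j)\rho_j^*$ to every lift of $T_j$ in $\widetilde M=\Sigma\times S^1$.
All these classes take the value $f$ on the fiber.
Let $n$ be their total value on $\partial\Sigma$.
It is a fixed nonconstant affine function of the total twist at $M$, since twists on the opposite sides preserve the $\rho_j$.
After we subtract $\pm nh^*$ on one lift, the total value is zero, so the classes extend to a class $x$ on $\widetilde M$.

For every choice of one weight $w^{(j)}$ of the class of each $\rho_j$, take a copy of $\widetilde M$ with class $w^{(1)}\cdots w^{(r)}x$.
For each $j$, the uncorrected classes on the lifts of $T_j$ fall into groups in which only $w^{(j)}$ varies.
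Each group agrees with the nonzero boundary values of an integer multiple of the class of $\rho_j$.
Glue to it a new copy of the neighboring cover that carries this multiple.
Now $x^+=x^-$ except on the corrected tori, where they are congruent modulo $n$.
The sum in \eqref{link} is $\pm nf\sum(w^{(1)}\cdots w^{(r)})^2$.
Hence $n$ is bounded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{riblemma}, it suffices to show that every tame family is finite.
Suppose not.
By Lemma \ref{tame}(1), there is a tame sequence of distinct irreducible manifolds $Y_i$.
Liu \cite{Liu} proved that, for each $d\ne0$, a closed $3$-manifold maps with degree $d$ onto only finitely many $3$-manifolds.
By this and Lemma \ref{tame}(2), we may replace the $Y_i$ by covers of bounded degree.
We pass to subsequences without comment.

There are finitely many flat manifolds.
A spherical, Nil or Sol manifold has a cover of universally bounded degree that is, respectively, a lens space, a circle bundle over the torus, or a torus bundle with Anosov monodromy.
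Lemma \ref{tame}(3) bounds the order of the group, the Euler number, or the trace of the monodromy.
This leaves finitely many manifolds.
For all other $Y_i$, a cover of degree at most $4$ removes the Klein bottles and the nonorientable base orbifolds from the geometric decomposition.
So we may assume that $Y_i$ is a union of pieces along a possibly empty set of tori, with no two fibers matched.

The hyperbolic pieces have bounded total volume, so we may assume that their number is constant.
By the J{\o}rgensen--Thurston theorem \cite{Thurston}, each of them is either independent of $i$ or of the form $M(s_i)$, with $M$ a fixed hyperbolic piece and $s_i$ divergent.
By (F2) and Proposition \ref{key}(1), there is an $m\ge12$ such that all of them have $m$-standard representations.

Next consider a Seifert piece with base $O$ and with $r$ boundary tori.
Then $r\le6|\chi(O)|$.
Take a cover as in (F4), of degree $d$, say.
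Capping off its base gives a closed surface with first Betti number at least
$$\frac{d\,|\chi(O)|}{m}-\frac{dr}{m^2}\ \ge\ \frac{d\,|\chi(O)|}{2m}.$$
Classes pulled back from this surface vanish on the boundary of the cover.
Now glue suitable multiples of the regular representations of these deck groups and of the representations of the hyperbolic pieces.
By Shapiro's lemma and Mayer--Vietoris, the resulting representation $\alpha$ satisfies
$$\dim H^1(Y_i;\alpha)\ \ge\ \frac{\dim\alpha}{2m}\sum_O|\chi(O)|.$$
Tameness bounds the sum.
So we may assume that the number of Seifert pieces is constant, as are the genus, the number of boundary circles and the number of cone points of each base.
We may also assume that each cone order is constant or tends to infinity.

Remove the singular fibers whose orders tend to infinity.
If a closed Seifert piece remains, then $Y_i$ fibers over a fixed orbifold.
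A cover of bounded degree is then a circle bundle over a fixed surface, and its Euler number is bounded by Lemma \ref{tame}(3), a contradiction.
There are only finitely many Seifert fibered spaces with nonempty boundary over a fixed orbifold.
Thus every piece of $Y_i$, hyperbolic or not, is either fixed or a divergent filling of a fixed piece.

For sufficiently divisible $m$, all pieces now have $m$-standard representations of bounded dimension.
By Proposition \ref{key}(2), no divergent filling occurs.
So all pieces are fixed, and we may fix the pairing of their boundary tori as well.
This contradicts Proposition \ref{gluing}.
\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{proof2}

Both parts rest on extending a representation that is not unitary.
For the second part we need the following version of the Gerstenhaber--Rothaus theorem.

\begin{proposition}\label{division}
Let $W$ be a ribbon $\Z/2$-homology cobordism from $Y$ to $Y_+$, and let $D$ be a quaternion division algebra over a number field $k$.
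Every homomorphism $\rho\colon\pi_1Y\to SL_1(D)$ extends to a homomorphism $\pi_1W\to SL_1(D\otimes_kk')$ for some extension $k'/k$ of odd degree.
\end{proposition}

\begin{proof}
Let $g=(g_1,\dots,g_p)$ generate $\pi_1Y$.
The group $\pi_1W$ is obtained by adding generators $x=(x_1,\dots,x_n)$ and relators $r=(r_1,\dots,r_n)$, whose matrix of exponent sums in $x$ has odd determinant.
Let $G$ be the algebraic group $SL_1(D)$ over $k$, and consider
$$f\colon G^{p+n}\to G^{p+n},\qquad f(a,x)=(a,r(a,x)).$$
Over $\C$, this is the complexification of the same map for $SU(2)$.
The topological degree of that map is the determinant above.
The nonreal preimages of a generic real point come in conjugate pairs.
Hence $f$ is finite \'etale of odd degree over some dense open set $\Omega$.

Since $G$ is smooth and connected, the point $(\rho(g),1)$ lifts to a $k[[t]]$-point whose generic point lies in $\Omega$.
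The fiber of $f$ over this generic point has a point $(a,x)$ over an extension of $k((t))$ of odd degree.
This extension has the form $k'((s))$, with $[k':k]$ odd.
So $D\otimes_kk'$ is still a division algebra.
If an element of $(D\otimes_kk')((s))$ has valuation $\nu$, its reduced norm therefore has valuation $2\nu$.
The $x_j$ have reduced norm $1$, so they are power series in $s$.
Setting $s=0$ gives the extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For a flat complex vector bundle $\rho$ over a closed $3$-manifold, let $\beta(\rho)\in\R$ be its Borel invariant.
It is a constant multiple of $\int\tr((h^{-1}\nabla h)^3)$, where $h$ is any Hermitian metric.
It is invariant under flat cobordism, pullback by maps of degree one, and induction from finite covers.
For $SL_2(\C)$ it is the volume of the representation.
The Borel class is bounded \cite{BBI}, so $\beta$ vanishes on manifolds of simplicial volume zero.

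(1) By Theorem \ref{thm1}, it suffices to show that $\|Y\|=0$ for every $Y\le Y_+$.
Suppose that $\|Y\|>0$.
Sun \cite{Sun} proved that such a $Y$ has, for every closed $3$-manifold, a finite cover mapping to it with degree one.
Apply this to the Weeks manifold, whose holonomy is carried into $SU(2)$, up to conjugacy, by a field automorphism of $\C$ \cite{MR}.
Pull the holonomy back to the cover and induce it to $Y$.
We obtain a representation $\rho$ with $\beta(\rho)\ne0$ that has a unitary Galois conjugate.
(Galois conjugation is used in a similar way in \cite{MNT}.)
The conjugate extends over the ribbon cobordism, and hence so does $\rho$.
Thus $Y_+$ has a representation with $\beta\ne0$, which contradicts $\|Y_+\|=0$.

(2) Apply Proposition \ref{division} to the holonomy, and embed $k'$ in $\C$ over $k$.
This extends the holonomy to $\pi_1W\to SL_2(\C)$.
The restriction to $Y_+$ has volume $\operatorname{vol}(Y)=v_3\|Y\|$, where $v_3$ is the volume of the regular ideal tetrahedron.
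Every representation of $\pi_1Y_+$ in $SL_2(\C)$ has volume at most $v_3\|Y_+\|$.
Hence $\|Y\|\le\|Y_+\|$, and Theorem \ref{thm1} gives the finiteness.
\end{proof}

\end{document}
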